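\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Na}{\nabla}
\newcommand{\bn}{\overline{\nabla}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title{On the Rigidity of the Wang--Yau Quasilocal Mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Wang--Yau mass is non-negative under the dominant energy condition and
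vanishes for surfaces in Minkowski space. In this paper we study whether zero
mass forces flatness. The answer is negative: every pp-wave satisfying the
dominant energy condition, vacuum or not, contains spheres of zero mass. We then
show that pp-waves are the only exception. A compact initial data set with
trivial second homology and zero Wang--Yau mass is locally a slice of a pp-wave.
In particular the mass is strictly positive once the dominant energy condition
is strict at one point. The proof uses the level set formulae with boundary and
corner terms from \cite{T}, together with an area estimate from \cite{DS}.
\end{abstract}

\maketitle

\section{Introduction}
A positive mass theorem has two parts, an inequality and a description of the
case of zero mass. For compact regions both parts were established by Shi and
Tam \cite{ST} for the Brown--York mass, and by Liu and Yau \cite{LY} for its
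spacetime version. The Liu--Yau mass can however be positive for surfaces in
Minkowski space (\cite{OST}, \cite{MST}). To remove this defect, Wang and Yau
(\cite{WY1}, \cite{WY2}) attached an energy $E(\tau)$ to each observer, described
by a time function $\tau$ on the surface, and defined the mass $m_{WY}$ as the
infimum of $E(\tau)$ over admissible $\tau$. They proved that $m_{WY}\ge0$ under
the dominant energy condition, and that it vanishes in Minkowski space.

The converse is more delicate, because the observers form a non-compact family.
A rigidity statement for one observer with zero energy says nothing about an
infimum which is not attained. Local minimisers of $E$, and global ones in
special situations, are studied in \cite{MTX} and \cite{CWY1}, and small spheres
in \cite{CWY2}. To our knowledge it has not been decided whether $m_{WY}=0$
implies flatness, nor even whether $m_{WY}>0$ for every region containing
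massive matter. We address both questions.

Throughout, $(\Omega^3,g,k)$ is a smooth, compact, connected and orientable
initial data set. Its boundary $\Sigma$ is a 2-sphere with $H>|\tr_\Sigma k|$,
where $H$ is the mean curvature for the outward normal. We write $m_{WY}(\Omega)$
for the infimum of $E(\tau)$ over those $\tau$ which are admissible with respect
to $\Omega$ (Definition \ref{adm}).

\begin{defn}\label{ppdef}
$(\Omega,g,k)$ is of pp-wave type if there is a smooth function $u$ on $\Omega$
with nowhere vanishing gradient such that
\[
\Na^2u+|\Na u|k=0,\qquad \mu|\Na u|+\langle J,\Na u\rangle=0 .
\]
\end{defn}

By Lemma \ref{pp}, such data are locally slices of a pp-wave, that is, of a
spacetime with metric
\begin{equation}\label{wave}
-dt^2+(dx^1)^2+(dx^2)^2+dz^2+F(x^1,x^2,z-t)\,(dz-dt)^2 .
\end{equation}
The metric \eqref{wave} satisfies the dominant energy condition when
$F_{11}+F_{22}\le0$, and it is vacuum when $F_{11}+F_{22}=0$.

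\begin{thm}\label{main}
Assume that $(\Omega,g,k)$ satisfies the dominant energy condition and
$H_2(\Omega,\mathbb Z)=0$. If $m_{WY}(\Omega)=0$, then $(\Omega,g,k)$ is of
pp-wave type. If moreover the infimum is attained, then $(\Omega,g,k)$ arises
from an isometric immersion into Minkowski space.
\end{thm}

\begin{cor}\label{strict}
Assume the dominant energy condition and $H_2(\Omega,\mathbb Z)=0$. Then
$m_{WY}(\Omega)>0$ in each of the following cases:
\begin{enumerate}
\item $\mu>|J|$ at some point,
\item $k=0$ and $g$ is not flat,
\item $\Omega$ lies in a vacuum spacetime whose Weyl tensor, at some interior
point of $\Omega$, is neither zero nor of Petrov type N.
\end{enumerate}
\end{cor}

The pp-waves in Theorem \ref{main} do occur.

\begin{thm}\label{zero}
There is $\delta_0>0$ with the following property. Let $F$ be smooth with
$\|F\|_{C^3(\R^3)}\le\delta_0$, and let $\Omega$ be the unit coordinate ball in
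the slice $\{t=0\}$ of \eqref{wave}. If $F_{11}+F_{22}\le0$ on $\Omega$, then
\[
m_{WY}(\Omega)=0 .
\]
\end{thm}

\begin{cor}\label{counter}
Every point of a pp-wave satisfying the dominant energy condition lies in a
spacelike ball of zero Wang--Yau mass. There are vacuum initial data sets,
arbitrarily close to the Euclidean unit ball, which have zero Wang--Yau mass and
cannot be immersed into Minkowski space. For these, no admissible observer
minimises the energy.
\end{cor}

The Wang--Yau mass thus behaves like the Lorentzian length of an energy-momentum
vector, which is null for pure radiation. Szabados proved a characterisation of
this kind for the Dougan--Mason mass (\cite{Sz1}, see also \cite{Sz2}). The role
of pp-waves in the case $E=|P|$ of the positive mass theorem is discussed in
\cite{BC}, \cite{HL} and \cite{HZ}.

To prove Theorem \ref{main} we measure the boost of an observer by
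\[
\cA(\tau)=\int_\Sigma\sqrt{1+|D\tau|^2},
\]
where $D$ is the connection of $\Sigma$. Large boosts are controlled by the
following estimate. It needs only the convexity condition of Section
\ref{Hamiltonian}, and not admissibility.

\begin{thm}\label{coercive}
Assume the dominant energy condition and $H_2(\Omega,\mathbb Z)=0$. If
$(\Omega,g,k)$ is not of pp-wave type, then there are $c,C>0$ such that
\[
E(\tau)\ge c\,\cA(\tau)-C
\]
for all $\tau$ satisfying the convexity condition.
\end{thm}

Our starting point is the work of Tsang \cite{T}, which builds on \cite{HKK} and
\cite{HMT}. There the boundary term in the level set formula for a spacetime
harmonic function is identified with the Hamiltonian of a null vector field, and
the formulae on the two sides of a corner are added to give a lower bound for the
ADM mass. We use both steps. For large boosts, we show that the Wang--Yau energy
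dominates the null Hamiltonian up to an error which is small compared with
$\cA(\tau)$. For bounded boosts, we apply the corner formula to the Jang graph
glued to a Shi--Tam extension. The null Hamiltonian, optimised over the normal
gauge, was used earlier by Alaee, Khuri and Yau \cite{AKY} to define a different
quasilocal mass. The argument which keeps the harmonic coordinates from
degenerating is due to Dong and Song \cite{DS}, and it was first applied to Jang
graphs in \cite{ABKK}.

\begin{rem}
In \cite{WY2}, the hypersurface on which the Jang equation is solved may be
chosen depending on $\tau$. This can only lower the infimum, which stays
non-negative in a spacetime with the dominant energy condition. Hence the
vanishing of the mass in Theorem \ref{zero}, and so the failure of rigidity, holds
for that convention as well. Theorem \ref{coercive} does not involve the Jang
equation. In Theorem \ref{main} the hypersurface is fixed, and we do not know
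whether this restriction can be removed. The assumption on $H_2$ is the usual one
in the level set method.
\end{rem}

The paper is arranged as follows. Section \ref{Preliminaries} recalls pp-waves and
the Wang--Yau energy. In Section \ref{Boundary}, the boundary formula is written
in a form comparable with that energy, and Theorem \ref{coercive} is proved in
Section \ref{Large}. Section \ref{Corners} treats Jang graphs with corners.
Theorem \ref{main} is proved in Section \ref{Rigidity}, and Theorem \ref{zero} in
Section \ref{Waves}.

\section{Preliminaries}\label{Preliminaries}
\subsection{Initial data sets and pp-waves}
We set $\pi=k-(\tr k)g$,
\[
\mu=\tfrac12\left(R_g+(\tr k)^2-|k|^2\right),\qquad J=\Div\pi ,
\]
and the dominant energy condition is $\mu\ge|J|$. In a spacetime with future unit
normal $n$ we have $k(X,Y)=\langle\Na_Xn,Y\rangle$. The spacetime Hessian of a
function $u$ is
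\[
\cS u=\Na^2u+|\Na u|k ,
\]
and $u$ is spacetime harmonic if $\tr\cS u=0$. Where $\Na u\neq0$, the equation
$\cS u=0$ says that the null vector $|\Na u|n+\Na u$ is parallel along $\Omega$.
In \eqref{wave} the gradient of $z-t$ is null and parallel, and the Einstein
tensor is $-\frac12(F_{11}+F_{22})(dz-dt)^2$. So every spacelike slice of
\eqref{wave}, and in particular of Minkowski space, is of pp-wave type with
$u=z-t$. The converse is well known (cf. \cite{BC}, \cite{HZ}).

\begin{lma}\label{pp}
Suppose $(\Omega,g,k)$ is of pp-wave type and satisfies the dominant energy
condition. Then $\mu=|J|$, the level sets of $u$ are flat, and each interior point
has a neighbourhood which is a slice of a pp-wave.
\end{lma}
\begin{proof}
Definition \ref{ppdef} and $\mu\ge|J|$ give $J=-\mu\Na u/|\Na u|$. Consider the
Lorentzian metric $g+2\,du\,dv$ on $\Omega\times\R$. The field $\partial_v$ is
Killing and is the gradient of $u$, so it is null and parallel. Declare it to be
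future directed. Then $\partial_v=|\Na u|n+\Na u$ along $\{v=0\}$, and this slice
has second fundamental form $-\Na^2u/|\Na u|=k$.

The scalar curvature of this metric is $2K_u$, where $K_u$ is the Gauss curvature
of the level sets of $u$, and the Ricci tensor annihilates $\partial_v$. Evaluating
the Einstein tensor on $(n,\partial_v)$ gives
$K_u|\Na u|=\mu|\Na u|+\langle J,\Na u\rangle=0$. So locally
\[
g=(dx^1)^2+(dx^2)^2+2Y_a\,dx^a du+Y_0\,du^2 .
\]
The equations $J(\partial_1)=J(\partial_2)=0$ say that
$\partial_1Y_2-\partial_2Y_1$ depends only on $u$. A $u$-dependent rotation of
$(x^1,x^2)$ makes it zero, and then a shift of $v$ removes $Y_1$ and $Y_2$. The
result has the form \eqref{wave}.
\end{proof}

\subsection{Hamiltonian formulation of the Wang--Yau energy}\label{Hamiltonian}
Let $\sigma$ be the metric of $\Sigma$, with Laplacian $\Delta$ and Gauss curvature
$K$, and let $\nu$ be the outward unit normal. Put
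\[
p=\tr_\Sigma k,\qquad \alpha=k(\nu,\cdot)|_{T\Sigma} .
\]
For a smooth function $\tau$ on $\Sigma$, let $A=\sqrt{1+|D\tau|^2}$ and
$\hat\sigma=\sigma+d\tau^2$. Then $d\hat\sigma=A\,d\sigma$, so $\cA(\tau)$ is the
area of $\hat\sigma$. The \emph{convexity condition} is that $\hat\sigma$ has
positive Gauss curvature, that is,
\begin{equation}\label{convex}
K+A^{-2}\det D^2\tau>0 .
\end{equation}
In this case $\hat\sigma$ is realised by a strictly convex surface
$\hat\Sigma\subset\R^3$ (\cite{N}), whose mean curvature is denoted by $\hat H$.

The generalised mean curvature of \cite{WY2}, in the normal frame boosted by an
angle $\vt$, is
\[
\fh(\tau,\vt)=A(H\cosh\vt+p\sinh\vt)+\alpha(D\tau)+\langle D\vt,D\tau\rangle .
\]
The canonical gauge of \cite{WY2} is the one minimising $\int_\Sigma\fh$, and the
energy is
\begin{equation}\label{energy0}
8\pi E(\tau)=\int_{\hat\Sigma}\hat H\,d\hat\sigma
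-\min_{\vt}\int_\Sigma\fh(\tau,\vt)\,d\sigma .
\end{equation}
To make this explicit, write $H=b\cosh\vt_0$ and $p=b\sinh\vt_0$ with $b>0$, and
put $\beta=\alpha-d\vt_0$. For $s>0$ let
\[
G(s,Y)=\max_{\phi\in\R}(\phi Y-s\cosh\phi)=Y\arsinh(Y/s)-\sqrt{s^2+Y^2} .
\]
This function is even in $Y$ and homogeneous of degree one, and
\begin{equation}\label{dG}
0\le-\partial_sG\le1+|Y|/s,\qquad |\partial_YG|\le|Y|/s .
\end{equation}
After an integration by parts,
\begin{equation}\label{gauge}
\int_\Sigma\fh(\tau,\vt)=\int_\Sigma\Big(bA\cosh(\vt+\vt_0)
-(\vt+\vt_0)\Delta\tau+\beta(D\tau)\Big).
\end{equation}
Minimising pointwise, we get
\begin{equation}\label{energy}
8\pi E(\tau)=\int_{\hat\Sigma}\hat H\,d\hat\sigma
+\int_\Sigma G(bA,\Delta\tau)-\int_\Sigma\beta(D\tau).
\end{equation}

\subsection{The Jang equation and admissibility}
For a function $f$ on $\Omega$, set $\bar g=g+df^2$, $W=\sqrt{1+|\Na f|^2}$ and
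\[
w=\frac{\Na f}{W},\qquad h=\frac{\Na^2f}{W},\qquad T=h-k,\qquad q=T(w,\cdot).
\]
Bars refer to $\bar g$. We have $d\bar V=W\,dV$, and for any function $\phi$,
\begin{equation}\label{jangid}
\bn^2\phi=\Na^2\phi-d\phi(w)\,h,\qquad dW=W\big(k(w,\cdot)+q\big).
\end{equation}
The Jang equation is $\tr_{\bar g}T=0$. For a solution, the Schoen--Yau identity
\cite{SY} reads
\begin{equation}\label{SYid}
\bar R=2\big(\mu-J(w)\big)+|T|_{\bar g}^2+2|q|_{\bar g}^2-2\Div_{\bar g}q .
\end{equation}
If $f=\tau$ on $\Sigma$, then $\bar g$ induces $\hat\sigma$ on $\Sigma$. By
\cite[Section 4]{WY2}, the mean curvature $\bar H$ of $\Sigma$ for the outward
$\bar g$-unit normal $\bar\nu$ satisfies
\begin{equation}\label{WYid}
A\big(\bar H-q(\bar\nu)\big)=\fh(\tau,\vt_f),\qquad\text{where }
\sinh\vt_f=-\nu(f)/A .
\end{equation}

\begin{defn}[cf. \cite{WY2} Section 5]\label{adm}
A function $\tau$ is admissible with respect to $\Omega$ if
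\begin{enumerate}
\item it satisfies the convexity condition \eqref{convex},
\item the Jang equation has a solution $f\in C^\infty(\Omega)$ with
$f|_\Sigma=\tau$,
\item $\fh(\tau,\vt_f)>0$ on $\Sigma$.
\end{enumerate}
\end{defn}

In Sections \ref{Boundary} to \ref{Rigidity} we assume the dominant energy
condition and $H_2(\Omega,\mathbb Z)=0$. As $\Sigma$ is a sphere, duality then
gives $H^1(\Omega,\R)=0$. Unless stated otherwise, $C$ denotes a constant depending
only on $(\Omega,g,k)$.

\section{Boundary formula}\label{Boundary}
For a spacetime harmonic function $u$ on $\Omega$, let
\[
I(u)=\int_\Omega\left(\frac{|\cS u|^2}{2|\Na u|}+\mu|\Na u|
+\langle J,\Na u\rangle\right),
\]
where the integrand is taken to be zero on $\{\Na u=0\}$. The integrand is
non-negative, and $I(cu)=cI(u)$ for $c>0$.

\begin{lma}[cf. \cite{T} Section 5, \cite{AKY}]\label{BF}
Let $\varphi$ be a Morse function on $\Sigma$, and let $N(t)$ be the number of
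components of $\{\varphi=t\}$. The spacetime harmonic function with
$u|_\Sigma=-\varphi$ satisfies
\begin{equation}\label{null}
I(u)\le2\pi\int_\R N(t)\,dt+\int_\Sigma G(b|D\varphi|,\Delta\varphi)
-\int_\Sigma\beta(D\varphi).
\end{equation}
\end{lma}
\begin{proof}
The Dirichlet problem has a solution which is $C^{2,\gamma}$ up to the boundary
(\cite[Section 4]{HKK}). Put $\eta=u|_\Sigma$, and let $e$ be a unit tangent to the
level curves of $\eta$. Lemmas 5.1 and 5.2 of \cite{T}, together with the
Gauss--Bonnet theorem, give
\[
\begin{split}
I(u)\le{}&2\pi\int_\R\chi(\{u=t\})\,dt
+\int_\Sigma\big(\pi(\Na u,\nu)-H|\Na u|\big)\\
&+\int_\Sigma\frac{\langle D\eta,D\nu(u)\rangle
-\nu(u)\big(\Delta\eta-D^2\eta(e,e)\big)}{|\Na u|} .
\end{split}
\]
Away from the finitely many critical points of $\eta$, define $\vt$ by
$\nu(u)=|D\eta|\sinh\vt$. Then $|\Na u|=|D\eta|\cosh\vt$, and the last integrand
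equals $\langle D\eta,D\vt\rangle$. Near a critical point we have $|D\eta|=O(r)$ and
$\vt=O(|\log r|)$, so we may integrate by parts. Since
$\pi(\Na u,\nu)=\alpha(D\eta)-p\,\nu(u)$, the two integrals over $\Sigma$ add up to
\[
\int_\Sigma\Big((\vt+\vt_0)\Delta\varphi-b|D\varphi|\cosh(\vt+\vt_0)
-\beta(D\varphi)\Big).
\]
By the definition of $G$, this is at most the sum of the last two terms in
\eqref{null}.

A closed component of a regular level set of $u$ would bound a region in $\Omega$,
because $H_2(\Omega,\mathbb Z)=0$. The maximum principle would make $u$ constant
there, which is impossible. So each component meets $\Sigma$ and has Euler
characteristic at most $1$. Hence $\chi(\{u=t\})\le N(-t)$ for almost every $t$.
\end{proof}

\section{Observers with large boost}\label{Large}
The right hand sides of \eqref{energy} and \eqref{null} have the same shape, and we
now compare them. Write $\cA=\cA(\tau)$ and $y=|\Delta\tau|/A$.

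\begin{lma}\label{apriori}
For every $\tau$ satisfying \eqref{convex}, we have $E(\tau)\ge-C\cA$ and
$|D^2\tau|\le A(y+C)$. If also $E(\tau)\le\cA$, then
\[
\int_{\hat\Sigma}\hat H\,d\hat\sigma+\int_\Sigma Ay\le C\cA,\qquad
\int_\Sigma y\le C\sqrt{\cA}+\frac{C\cA}{\log(1+\sqrt{\cA})} .
\]
\end{lma}
\begin{proof}
By \eqref{convex},
$|D^2\tau|^2=(\Delta\tau)^2-2\det D^2\tau\le A^2(y^2+2|K|)$. Next,
$G(bA,\Delta\tau)=A\,G(b,y)$ and
\[
G(b,y)\ge y\log(1+y/b)-y-b\ge\tfrac12y\log(1+y)-C .
\]
So \eqref{energy} gives
\[
\int_{\hat\Sigma}\hat H\,d\hat\sigma+\frac12\int_\Sigma Ay\log(1+y)
\le8\pi E(\tau)+C\cA .
\]
This proves all but the last estimate. For that one, split $\Sigma$ according to
whether $y\le\sqrt{\cA}$, and use $A\ge1$.
\end{proof}

The function $G(b|D\tau|,\Delta\tau)$ can be very large where $D\tau$ is small. For
this reason we perturb $\tau$ before applying Lemma \ref{BF}.

\begin{prop}\label{compare}
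Let $\eps\in(0,1)$, and let $\tau$ satisfy \eqref{convex} and $E(\tau)\le\cA$. Then
there is a spacetime harmonic function $u$ with $\int_\Sigma|\Na u|\ge\cA-C$ and
\[
I(u)\le8\pi E(\tau)+C\eps\cA+C_\eps\Big(1+\int_\Sigma y\Big),
\]
where $C_\eps$ depends only on $\eps$ and $(\Omega,g,k)$.
\end{prop}
\begin{proof}
Fix once and for all a smooth embedding $X:\Sigma\to\R^3$. For $a$ in the ball
$B_\eps\subset\R^3$, let $\ell_a=\langle a,X\rangle$ and $\tau_a=\tau+\ell_a$. We
have $|D\ell_a|+|D^2\ell_a|\le C\eps$, and $\tau_a$ is Morse for almost every $a$.

\smallskip
{\bf 1.} \emph{The choice of $a$.} We claim that at each point of $\Sigma$,
\begin{equation}\label{average}
\frac1{|B_\eps|}\int_{B_\eps}\log_+\frac{A}{|D\tau_a|}\,da\le\frac{C_\eps}{A} .
\end{equation}
Since $|D\tau_a|\ge A-C$, the integrand is at most $C/A$ where $A$ is large. Where
$A$ is bounded, we use that $a\mapsto D\ell_a$ is a linear surjection onto the
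tangent plane. It pushes the normalised measure of $B_\eps$ to a measure with
density at most $C\eps^{-2}$, and $\log_+(1/|v|)$ is integrable on $\R^2$. This
proves \eqref{average}.

As $|\Delta\tau_a|\le A(y+C)$, Fubini's theorem gives an $a\in B_\eps$ for which
$\tau_a$ is Morse and
\[
\int_\Sigma|\Delta\tau_a|\log_+\frac{A}{|D\tau_a|}
\le C_\eps\Big(1+\int_\Sigma y\Big).
\]
Let $u$ be the spacetime harmonic function with $u|_\Sigma=-\tau_a$. Then
$\int_\Sigma|\Na u|\ge\int_\Sigma|D\tau_a|\ge\cA-C$.

\smallskip
{\bf 2.} \emph{The physical term.} By \eqref{dG},
\[
\begin{split}
G(b|D\tau_a|,\Delta\tau_a)-G(bA,\Delta\tau_a)
&\le C+|\Delta\tau_a|\log_+\frac{A}{|D\tau_a|},\\
G(bA,\Delta\tau_a)-G(bA,\Delta\tau)&\le C(1+y).
\end{split}
\]
Also $|\beta(D\ell_a)|\le C$. Therefore
\begin{equation}\label{phys}
\begin{split}
&\int_\Sigma\Big(G(b|D\tau_a|,\Delta\tau_a)-\beta(D\tau_a)\Big)\\
&\qquad\le\int_\Sigma\Big(G(bA,\Delta\tau)-\beta(D\tau)\Big)
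+C_\eps\Big(1+\int_\Sigma y\Big).
\end{split}
\end{equation}

\smallskip
{\bf 3.} \emph{The reference term.} Regard the level curves of $\tau_a$ as closed
curves on $\hat\Sigma\subset\R^3$. By Fenchel's theorem each has total curvature at
least $2\pi$. Their normal curvature is at most $\hat H$, since $\hat\Sigma$ is
convex. Their geodesic curvature has modulus
$|\hat D^2\tau_a(\hat e,\hat e)|/|\hat D\tau_a|$, where $\hat D$ is the connection of
$\hat\sigma$ and $\hat e$ is the $\hat\sigma$-unit tangent. The coarea formula gives
\[
2\pi\int_\R N(t)\,dt\le\int_{\hat\Sigma}\Big(|\hat D\tau_a|\hat H
+|\hat D^2\tau_a(\hat e,\hat e)|\Big)d\hat\sigma .
\]
Here $|\hat D\tau_a|_{\hat\sigma}\le1+C\eps$ and $|\hat e|_\sigma\le1$. For any
function $\phi$,
\[
\hat D^2\phi=D^2\phi-A^{-2}\langle D\tau,D\phi\rangle D^2\tau .
\]
In particular $\hat D^2\tau=A^{-2}D^2\tau$, and so
\[
A\,|\hat D^2\tau_a|_\sigma\le\frac{|D^2\tau|}{A}+C\eps\big(A+|D^2\tau|\big).
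\]
With Lemma \ref{apriori}, we obtain
\begin{equation}\label{ref}
2\pi\int_\R N(t)\,dt\le\int_{\hat\Sigma}\hat H\,d\hat\sigma+C\eps\cA
+C\Big(1+\int_\Sigma y\Big).
\end{equation}
The proposition follows by inserting \eqref{phys} and \eqref{ref} into \eqref{null}
and using \eqref{energy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coercive}]
If the estimate fails, there are $\tau_j$ satisfying \eqref{convex} with
$E(\tau_j)<\cA_j/j-j$, where $\cA_j=\cA(\tau_j)$. By Lemma \ref{apriori},
$\cA_j\to\infty$ and $\int_\Sigma y_j=o(\cA_j)$. Apply Proposition \ref{compare} with
$\eps_j\to0$ slowly enough. This gives spacetime harmonic functions $u_j$ with
\[
I(u_j)=o\Big(\int_\Sigma|\Na u_j|\Big).
\]
Let $\zeta_j=|\Na u_j|^{1/2}$. Kato's inequality gives
$2|\Na\zeta_j|\le|\cS u_j|/\zeta_j+|k|\zeta_j$ where $\zeta_j\neq0$. With the trace
theorem,
\[
\int_\Sigma|\Na u_j|\le C\|\zeta_j\|_{W^{1,2}(\Omega)}^2
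\le C\Big(I(u_j)+\int_\Omega|\Na u_j|\Big).
\]
So we may rescale and add constants to arrange $\int_\Omega|\Na u_j|=1$,
$\int_\Omega u_j=0$ and $I(u_j)\to0$. Then $\zeta_j$ is bounded in $L^6$, and
\[
\|\cS u_j\|_{L^{3/2}}\le\big(2I(u_j)\big)^{1/2}\|\zeta_j\|_{L^6}\to0 .
\]
Hence $u_j$ is bounded in $W^{2,3/2}$, and a subsequence converges in $W^{1,3/2}$ to
a function $u$ with
\[
\int_\Omega|\Na u|=1,\qquad \Na^2u=-|\Na u|k,\qquad
\mu|\Na u|+\langle J,\Na u\rangle=0 .
\]
By Sobolev embedding and iteration, $\Na u$ is Lipschitz up to the boundary. The
inequality $|\Na|\Na u||\le|k||\Na u|$ shows that $\Na u$ vanishes nowhere, and then
$u$ is smooth. So $\Omega$ is of pp-wave type, a contradiction.
\end{proof}

\section{Jang graphs with corners}\label{Corners}
In this section $\tau$ is admissible, $f$ is the corresponding solution of the Jang
equation, and $E=E(\tau)$. The constants $C$ in this section are universal.

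\subsection{The mass formula}
By \eqref{WYid}, the function $H_+=\bar H-q(\bar\nu)$ is positive. Shi and Tam
(\cite[Theorem 2.1 and Lemma 4.2]{ST}) construct a scalar flat, asymptotically flat
metric on $\Sigma\times[0,\infty)$ with the following properties. Its boundary has
metric $\hat\sigma$ and mean curvature $H_+$, the leaves $\Sigma\times\{r\}$ have
positive mean curvature, and its ADM mass satisfies
\[
m\le\frac1{8\pi}\int_{\hat\Sigma}(\hat H-H_+)\,d\hat\sigma .
\]
By \eqref{WYid} and \eqref{energy0}, $m\le E$. Glue this extension to
$(\Omega,\bar g)$ and call the result $(M,\bar g)$. It has a corner along $\Sigma$,
and $H_2(M,\mathbb Z)=0$. In this section, norms, volumes and perimeters refer to
$\bar g$, and we set $T=0$ and $q=0$ outside $\Omega$.

\begin{prop}\label{massformula}
There are harmonic functions $u^1,u^2,u^3$ on $M$, of class $W^{2,s}_{loc}$ for
$s>3$ and asymptotic to the coordinate functions together with their first
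derivatives, such that for each $i$,
\[
16\pi E\ge\int_M\left(\frac{|\bn^2u^i|^2}{3|\bn u^i|}
+\Big(|T|^2+\frac12|q|^2\Big)|\bn u^i|\right).
\]
In particular $E\ge0$.
\end{prop}
\begin{proof}
We apply Theorem 1.1 and Corollary 6.1 of \cite{T} to $(M,\bar g,0)$; this
time-symmetric case goes back to \cite{HMT}. They provide harmonic functions
$u=u^i$ as stated, with
\[
16\pi m\ge\int_{M\setminus\Sigma}\left(\frac{|\bn^2u|^2}{|\bn u|}
+\bar R|\bn u|\right)+2\int_\Sigma(\bar H-H_+)|\bn u| .
\]
No sign condition on the jump is needed for this inequality. In our case the jump
is $q(\bar\nu)$. Insert \eqref{SYid}, drop the non-negative term $\mu-J(w)$, and
integrate $\Div_{\bar g}q$ by parts over $\Omega$. The resulting boundary term
cancels the corner term, and we are left with
\[
16\pi m\ge\int_M\left(\frac{|\bn^2u|^2}{|\bn u|}+\big(|T|^2+2|q|^2\big)|\bn u|
+2\langle q,\bn|\bn u|\rangle\right).
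\]
Finally $2|q||\bn|\bn u||\le\frac32|q|^2|\bn u|+\frac23|\bn^2u|^2/|\bn u|$.
\end{proof}

\subsection{Non-degeneracy of the harmonic coordinates}
Let $U=(u^1,u^2,u^3):M\to\R^3$, which is $C^1$. Orient $M$ by the coordinates at
infinity. Let $Z(x)$ be the distance from $dU_x$ to the set of orientation
preserving linear isometries $T_xM\to\R^3$. The function $Z$ is continuous, lies in
$W^{1,2}_{loc}$, tends to zero at infinity, and satisfies $|\bn Z|\le|\bn^2U|$. Where
$Z\le\frac12$, the singular values of $dU$ lie in $[\frac12,\frac32]$ and
$\det dU\ge\frac18$. So Proposition \ref{massformula} gives
\begin{equation}\label{good}
\int_{\{Z\le1/2\}}\Big(|\bn^2U|^2+|T|^2+|q|^2\Big)\le CE .
\end{equation}

If $B\subset M$ is a bounded set of finite perimeter and $Z\le\frac12$ on
$\partial B$, then
\begin{equation}\label{iso}
\Big|\int_B\det dU\Big|\le C\Per(B)^{3/2}.
\end{equation}
Indeed, the degree of $U|_B$ is an integer valued function $d$ on $\R^3$ with compact
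support. Its integral is $\int_B\det dU$, and its total variation is at most
$\frac94\Per(B)$. Since $|d|\le|d|^{3/2}$, \eqref{iso} follows from the Sobolev
inequality in $\R^3$.

\begin{lma}[cf. \cite{DS}, \cite{ABKK}]\label{area}
Let $P(t)=\Per(\{Z>t\})$. The essential infimum of $P$ over $(0,\frac12)$ is at most
$CE^2$.
\end{lma}
\begin{proof}
Suppose $P\ge P_0>0$ almost everywhere on $(0,\frac12)$. Let
\[
V(t)=\int_{\{Z>t\}}\det dU,\qquad \Phi(t)=\max\{P_0,|V(t)|^{2/3}\}.
\]
By \eqref{iso}, $\Phi\le CP$ almost everywhere. Put
$Y=\{0<Z<\frac12,\ \bn Z\neq0\}$. The coarea formula and \eqref{good} give
\[
\frac12\le C\int_0^{1/2}\frac{P}{\Phi}\,dt=C\int_Y\frac{|\bn Z|}{\Phi(Z)}
\le CE^{1/2}\Big(\int_Y\Phi(Z)^{-2}\Big)^{1/2}.
\]
The function $V$ is non-increasing. The image under $Z$ of the volume measure of $Y$
is at most $-8\,dV$, and it has no atoms, because $\bn Z=0$ almost everywhere on each
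level set of $Z$. Changing variables to $v=V(t)$, we get
\[
\int_Y\Phi(Z)^{-2}\le8\int_\R\frac{dv}{\max\{P_0^2,|v|^{4/3}\}}=64P_0^{-1/2}.
\]
Hence $P_0\le CE^2$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{Rigidity}
\begin{prop}\label{bounded}
Suppose there are admissible $\tau_j$ with $E(\tau_j)\to0$ and $\cA(\tau_j)$
bounded. Then $(\Omega,g,k)$ arises from an isometric immersion into Minkowski
space.
\end{prop}
\begin{proof}
We use the objects of Section \ref{Corners} with an index $j$, and pass to
subsequences freely. Constants may depend on $\sup_j\cA(\tau_j)$.

\smallskip
{\bf 1.} \emph{Removing a small set.} By Lemma \ref{area}, there are
$t_j\in(0,\frac12)$ such that $B_j=\{Z_j>t_j\}$ has $\Per(B_j)\to0$. The extension is
foliated by mean convex surfaces, so $\Per(\Omega)\le\Per(\Omega\cup B_j)$ in $M_j$.
By submodularity of the perimeter,
\[
\Per(\Omega\cap B_j)\le\Per(B_j)\to0 .
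\]
This perimeter includes the part of the boundary lying on $\Sigma$. As
$\bar g_j\ge g$, the same holds for the perimeter measured with $g$. The
isoperimetric inequality of the fixed manifold $(\Omega,g)$ then gives
$\Vol_g(\Omega\cap B_j)\to0$.

Let $\Omega_j=\Omega\setminus B_j$. Its perimeter in $M_j$ is at most
$\cA(\tau_j)+\Per(B_j)$. So \eqref{iso} and $\det dU_j\ge\frac18$ give
\begin{equation}\label{vol}
\int_{\Omega_j}W_j\,dV=\Vol_{\bar g_j}(\Omega_j)\le C .
\end{equation}
By \eqref{good} and the Cauchy--Schwarz inequality,
\begin{equation}\label{L1}
\int_{\Omega_j}\Big(|\bn^2U_j|_{\bar g_j}+|T_j|_{\bar g_j}
+|q_j|_{\bar g_j}\Big)W_j\,dV\to0 .
\end{equation}
From now on we work on $(\Omega,g)$, and $o(1)$ denotes a measure on the interior of
$\Omega$ whose total variation tends to zero. Thus $\Na\mathbf 1_{\Omega_j}=o(1)$.

\smallskip
{\bf 2.} \emph{A bound on the slope.} Let $\rho_j=\mathbf 1_{\Omega_j}W_j^{-1}$. We
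have $|q_j|_g\le W_j|q_j|_{\bar g_j}$, so \eqref{jangid} and \eqref{L1} give
\begin{equation}\label{rho}
\Na\rho_j=-\rho_j\,k(w_j,\cdot)+o(1).
\end{equation}
By compactness in $BV$, $\rho_j\to\rho$ in $L^1$ and almost everywhere, with
$|\Na\rho|\le|k|\rho$. Hence $\rho$ is Lipschitz, and it is either identically zero
or positive on $\Omega$. The first case is excluded by \eqref{vol} and Fatou's lemma.
So $\rho\ge3c$ for some $c>0$.

Take a smooth $\psi:\R\to[0,1]$ with $\psi=0$ on $(-\infty,c]$ and $\psi=1$ on
$[2c,\infty)$. Let $\zeta_j=\psi(\rho_j)=\mathbf 1_{\Omega_j}\psi(W_j^{-1})$. The
volume of $\{\rho_j\le2c\}$ tends to zero, so \eqref{jangid} and \eqref{L1} give
\[
\zeta_j\to1\ \text{almost everywhere},\qquad \Na\zeta_j=o(1).
\]
On the support of $\zeta_j$ we have $W_j\le1/c$. There $\bar g_j$ is uniformly
equivalent to $g$, and $df_j$ and $dU_j$ are uniformly bounded.

\smallskip
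{\bf 3.} \emph{The limit.} Let $\theta_j^0=\zeta_j\,df_j$ and
$\theta_j^i=\zeta_j\,du_j^i$ for $i=1,2,3$. By \eqref{jangid} and \eqref{L1},
\[
\Na\theta_j^0=\zeta_jW_j\,k+o(1),\qquad
\Na\theta_j^i=\theta_j^i(w_j)\,k+o(1).
\]
These forms are bounded in $L^\infty\cap BV$, so they converge in $L^1$ and almost
everywhere. Their limits satisfy
\[
\Na\theta^0=Wk,\qquad \Na\theta^i=\theta^i(w)\,k ,
\]
where $W=\sqrt{1+|\theta^0|^2}$ and $w=(\theta^0)^\sharp/W$. It follows that all four
forms are smooth and closed, and hence exact.

Write $\theta^0=df$ and $\bar g=g+df^2$. Then $h=\Na^2f/W=k$, and \eqref{jangid}
shows that $\theta^1,\theta^2,\theta^3$ are parallel for $\bar g$. They are linearly
independent because $Z_j<\frac12$ on $\Omega_j$. After a constant linear change, they
are the differentials of functions $X^i$ with $\bar g=\sum_i(dX^i)^2$. So
\[
g=-df^2+\sum_{i=1}^3(dX^i)^2 ,
\]
and $(f,X^1,X^2,X^3)$ is an isometric immersion into $\R^{3,1}$. Its second
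fundamental form is $\Na^2f/W=k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take admissible $\tau_j$ with $E(\tau_j)\to0$. If $\Omega$ were not of pp-wave type,
then $\cA(\tau_j)$ would be bounded by Theorem \ref{coercive}. Proposition
\ref{bounded} would then immerse $\Omega$ into Minkowski space, and such data are of
pp-wave type. This contradiction proves the first statement. The second is
Proposition \ref{bounded} for a constant sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{strict}]
By Proposition \ref{massformula}, $m_{WY}(\Omega)\ge0$. If it is zero, then Theorem
\ref{main} and Lemma \ref{pp} apply, and in particular $\mu=|J|$. If $k=0$, then
$\Na u$ is parallel and the level sets of $u$ are flat, so $g$ is flat. In vacuum, the
Weyl tensor along $\Omega$ is determined by $(g,k)$. It therefore agrees with that of
a vacuum pp-wave, which at each point is zero or of type N.
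\end{proof}

\section{Spheres of zero mass in pp-waves}\label{Waves}
The slice $\{t=0\}$ of \eqref{wave} carries the data
\[
g=(dx^1)^2+(dx^2)^2+(1+F)\,dz^2,\qquad k=-\frac{\Na^2z}{|\Na z|}
\]
(cf. \cite[Section 2]{HL}). For $a,a'\in\{1,2\}$ we have
\[
k_{aa'}=0,\qquad k_{az}=\frac{F_a}{2\sqrt{1+F}},\qquad
k_{zz}=\frac{F_z}{2\sqrt{1+F}} .
\]
For small $\delta_0$ the unit sphere $\Sigma$ satisfies $H>|p|$. We consider observers
who follow the wave at almost the speed of light. Let $\lambda$ be large, and put
\[
L=\sqrt{1+\lambda^2},\qquad c=\lambda/L,\qquad s=Lz .
\]
We call $(x^1,x^2,s)$ the stretched coordinates. In this section all constants are
independent of $\lambda$.

\subsection{Solutions of the Jang equation}
\begin{lma}\label{jang}
If $\delta_0$ is small and $\lambda$ is large, the Jang equation has a smooth solution
$f=-\lambda z+\psi$ on the cylinder $\{(x^1)^2+(x^2)^2\le4\}$, with
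$\|\psi\|_{C^{2,1/2}}\le CL^{-3}$ in the stretched coordinates. It satisfies
\begin{equation}\label{Tsmall}
|T|_g+|q|_g\le CL^{-2},\qquad L/2\le W\le2L .
\end{equation}
\end{lma}
\begin{proof}
Since $\Na^2(-\lambda z)=\lambda|\Na z|k$, we have $WT=\Na^2\psi-eLk$, where
\[
e=\frac{W-\lambda|\Na z|}{L}
=\sqrt{\frac{1+\psi_1^2+\psi_2^2}{L^2}+\frac{(c-\psi_s)^2}{1+F}}
-\frac{c}{\sqrt{1+F}} .
\]
In the stretched coordinates,
\[
\bar g=(dx^1)^2+(dx^2)^2+(1+F)L^{-2}ds^2+(c\,ds-d\psi)^2 ,
\]
and the Jang equation is
\begin{equation}\label{stretched}
\bar g^{ij}\big(\psi_{ij}-\Gamma_{ij}^l\psi_l-e\,Lk_{ij}\big)=0 .
\end{equation}
Here $\Gamma$ denotes the Christoffel symbols of $g$. In these coordinates $\Gamma$
and $Lk$ are $O(\delta_0)$ in $C^1$, and $Lk_{ss}=O(L^{-1})$ in $C^1$. For small
$d\psi$, both $\bar g^{ij}-\delta^{ij}$ and $e$ are smooth functions of
$(d\psi,F,L^{-2})$ of size $O(|d\psi|+L^{-2})$.

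So \eqref{stretched} has the form $\Delta_0\psi=\mathcal N(\psi)$, where $\Delta_0$ is
the Euclidean Laplacian. On the ball of radius $r$ in $C^{2,1/2}$, the map
$\mathcal N$ into $C^{0,1/2}$ has Lipschitz constant at most $C(\delta_0+r+L^{-2})$.
When $\psi=0$ the metric $\bar g$ is diagonal, so only $k_{ss}$ contributes to
$\mathcal N(0)$. Hence $\|\mathcal N(0)\|_{C^{0,1/2}}\le CL^{-3}$.

With zero boundary values, $\Delta_0$ is an isomorphism from $C^{2,1/2}$ to
$C^{0,1/2}$ on the infinite cylinder. This follows from the barrier
$4-(x^1)^2-(x^2)^2$ and Schauder estimates. The contraction principle now gives
$\psi$, and it is smooth by elliptic regularity.

Each $z$-derivative costs a factor $L$, so $|\Na^2\psi|_g\le CL^{-1}$. Also
$|e|\le CL^{-2}$. These bounds give \eqref{Tsmall}.
\end{proof}

If $F$ does not depend on $z$, then $\psi=0$ and $f=-\lambda z$ is an exact solution.
In all cases we take $\tau=f|_\Sigma$.

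\subsection{Admissibility}
For $r\in[0,1]$ let
\[
g_r=(dx^1)^2+(dx^2)^2+(1+rF)\,dz^2,\qquad f_r=-\lambda z+r\psi ,
\]
and let $\hat\sigma_r$ be the metric induced on $\Sigma$ by $\bar g_r=g_r+df_r^2$.
Then $\hat\sigma_1=\hat\sigma$. The metric $\bar g_0$ is Euclidean in the stretched
coordinates, and there $\Sigma$ is the ellipsoid with semi-axes $1,1,L$. Its mean
curvature $H_0$ is at least $1$ and bounds its second fundamental form. It lies in a
ball of radius $L$, so its total mean curvature is at most $8\pi L$.

\begin{lma}\label{admissible}
If $\delta_0$ is small and $\lambda$ is large, each $\hat\sigma_r$ has positive Gauss
curvature, and
\begin{equation}\label{hclose}
\fh(\tau,\vt_f)\,d\sigma=\big(1+O(L^{-2})\big)H_0\,d\hat\sigma_0 .
\end{equation}
In particular $\tau$ is admissible.
\end{lma}
\begin{proof}
For the first claim we use the original coordinates $(x^1,x^2,z)$. The second
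fundamental form $h_r$ of the graph of $f_r$ over $g_r$ has components
$O(\delta_0+L^{-2})$. By the Gauss equation for the graph, so does the curvature
tensor of $\bar g_r$. Let $\varrho=\frac12((x^1)^2+(x^2)^2+z^2)$. By \eqref{jangid},
its Hessian for $\bar g_r$ is $\delta_{ij}+O(\delta_0+L^{-2})$. On $\Sigma$ we have
$|d\varrho|_{\bar g_r}\le|d\varrho|_{g_r}\le2$.

Take a basis of $T\Sigma$ which is orthonormal for $\delta_{ij}$, and compute
determinants in it. The Gauss equation for $\Sigma$ in $\bar g_r$ gives
\[
K_{\hat\sigma_r}\det\hat\sigma_r
=\frac{\det(\bn^2\varrho|_{T\Sigma})}{|d\varrho|_{\bar g_r}^2}+O(\delta_0+L^{-2})
\ge\frac14-C(\delta_0+L^{-2})>0 .
\]

In the stretched coordinates, $\bar g_1-\bar g_0=O(L^{-2})$ in $C^1$. Hence
\[
\bar H=H_0+O(L^{-2})(1+H_0),\qquad
d\hat\sigma=\big(1+O(L^{-2})\big)d\hat\sigma_0 .
\]
Moreover $|q(\bar\nu)|\le|q|_g\le CL^{-2}$. As $H_0\ge1$, \eqref{hclose} follows from
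\eqref{WYid}.
\end{proof}

\subsection{Proof of Theorem \ref{zero}}
Let $\mathcal M(r)$ be the total mean curvature of the isometric embedding of
$\hat\sigma_r$ into $\R^3$, and let $\hat H_r$ and $\widehat{II}_r$ be its mean
curvature and second fundamental form. The first variation formula for the total mean
curvature (\cite[Section 6]{WY2}, see also \cite{MST}) is
\[
\mathcal M'(r)=\frac12\int_\Sigma\big\langle\hat H_r\hat\sigma_r-\widehat{II}_r,\,
\partial_r\hat\sigma_r\big\rangle\,d\hat\sigma_r .
\]
The tensor $\hat H_r\hat\sigma_r-\widehat{II}_r$ is positive definite with trace
$\hat H_r$, and $|\partial_r\hat\sigma_r|_{\hat\sigma_r}\le CL^{-2}$. So
$|\mathcal M'|\le CL^{-2}\mathcal M$. Since $\mathcal M(0)\le8\pi L$, we get
$\mathcal M(1)\le\mathcal M(0)+CL^{-1}$. By \eqref{hclose},
\begin{equation}\label{first}
\int_{\hat\Sigma}\hat H\,d\hat\sigma-\int_\Sigma\fh(\tau,\vt_f)\,d\sigma\le CL^{-1}.
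\end{equation}

It remains to compare $\vt_f$ with the canonical gauge. As a function of $\vt$, the
integrand on the right of \eqref{gauge} has second derivative at least $bA\ge b$. Its
first derivative at $\vt_f$ is
\[
-H\nu(f)+pW-\Delta\tau=-W\tr_\sigma T ,
\]
which is $O(L^{-1})$ by \eqref{Tsmall}. Therefore
\begin{equation}\label{second}
\int_\Sigma\fh(\tau,\vt_f)-\min_\vt\int_\Sigma\fh(\tau,\vt)
\le\int_\Sigma\frac{(W\tr_\sigma T)^2}{2b}\le CL^{-2}.
\end{equation}
Adding \eqref{first} and \eqref{second} gives $E(\tau)\le CL^{-1}$, which tends to
zero as $\lambda\to\infty$. On the other hand, $\Omega$ is a ball satisfying the
dominant energy condition, so $m_{WY}(\Omega)\ge0$ by Proposition \ref{massformula}.
Hence $m_{WY}(\Omega)=0$. \qed

\begin{proof}[Proof of Corollary \ref{counter}]
Given a point of a pp-wave, translate it to the origin. Adding a multiple of $z-t$ to
$z+t$, we may assume $F(0)=0$. Dilating the coordinates and rescaling the metric
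replaces $F$ by $F(\eps\,\cdot)$, which tends to zero in $C^3_{loc}$ as $\eps\to0$.
After cutting off outside the ball of radius $2$, Theorem \ref{zero} applies. The
energy scales like a length, so the first statement follows.

For the others, take $F=\delta\big((x^1)^2-(x^2)^2\big)$ near $\Omega$, with
$\delta\neq0$ small. The data are vacuum. The spacetime curvature component
$R(\partial_1,\partial_z,\partial_z,\partial_1)=-\delta$ involves only vectors tangent
to $\Omega$, so it is determined by $(g,k)$ through the Gauss equation. Thus $\Omega$
cannot be immersed into Minkowski space. By Theorem \ref{zero} its mass is zero, and
by Theorem \ref{main} the infimum is not attained.
\end{proof}

\end{document}
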